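\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hm}{\mathcal{H}^{m}}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[The Liouville equation in higher dimensions]{Quantization and non-quantization of mass for the Liouville equation in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
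When planar solutions of $-\Delta v=\lambda e^v$ blow up as $\lambda\to0$, their mass $\lambda e^v\,dx$ concentrates in integer multiples of $8\pi$. We study this phenomenon in dimension $n\ge3$, for solutions bounded in $L^1_{\rm loc}$ with Dirichlet energy $O(|\log\lambda|)$. The mass and the normalized energy concentrate on an $(n-2)$-rectifiable set, with densities $\theta$ and $\Theta$, and the energy defines a stationary varifold. We prove that, almost everywhere, $\Theta\ge16\pi$ and
\[
\tfrac12\Big(\Theta-\sqrt{\Theta^2-16\pi\Theta}\Big)\le\theta\le8\pi\Big\lfloor\frac{\Theta}{16\pi}\Big\rfloor .
\]
In particular, the mass is quantized wherever the planar relation $\Theta=2\theta$ holds. In general it is not quantized: for every $n\ge3$, all values of $\theta$ in an interval $(\theta_0,8\pi]$ occur, with equality in the lower bound.
\end{abstract}

\maketitle

\section{Introduction}

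\subsection{The Liouville equation and the quantization question}
The Liouville equation with parameter $\lambda>0$ on an open set $\Omega\subseteq\R^n$ is
\begin{equation}\label{eq}
-\Delta v=\lambda e^v .
\end{equation}
It is the Euler--Lagrange equation of $\int(\frac12|\nabla v|^2-\lambda e^v)$. It describes, for instance, the equilibrium of an isothermal self-gravitating gas with density $\lambda e^v$, and we call $\lambda e^v\,dx$ the \emph{mass} of the solution. We consider sequences of solutions with $\lambda\to0$, and write
\[
L:=\log(1/\lambda).
\]

In the plane, the model solution with $\lambda=1$ is $U_0(w)=\log\frac{8}{(1+|w|^2)^2}$. Its rescalings $U_0(w/\eps)+4\log(1/\eps)$ solve \eqref{eq} with $\lambda=\eps^2$. They concentrate mass $8\pi$ and Dirichlet energy $16\pi L+o(L)$ at the origin. Brezis--Merle \cite{BM} proved that planar solutions with bounded mass blow up only at isolated points, each carrying mass at least $4\pi$. Li--Shafrir \cite{LS} showed that this mass is an integer multiple of $8\pi$; for the Dirichlet problem, see also Nagasaki--Suzuki \cite{NS}. This quantization underlies much of the existence theory for mean field equations on surfaces.

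For $n\ge3$ the equation is supercritical, and much less is known. Partial regularity was proved by Da Lio \cite{DL} for stationary solutions in dimension three, and by Wang \cite{Wa} for stable solutions. Da Lio--Hyder \cite{DH} studied three-dimensional stationary solutions with bounded energy. The analogue of planar bubbling is instead concentration in codimension two, with logarithmically divergent energy. For \eqref{eq} and related equations, examples have been built under rotational symmetry \cite{WYZ,AP}, and their mass per unit area is a multiple of the planar one. We are not aware of a general theory in this regime.

\begin{definition}
A sequence of smooth solutions $v_\lambda$ of \eqref{eq} on $\Omega$, with $\lambda\to0$, is \emph{admissible} if, for every $\Omega'\Subset\Omega$,
\begin{equation}\label{adm}
\limsup_{\lambda\to0}\Big(\int_{\Omega'}|v_\lambda|+\frac1L\int_{\Omega'}|\nabla v_\lambda|^2\Big)<\infty .
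\end{equation}
\end{definition}

For the Dirichlet problem on a bounded domain, the bound $\int_\Omega|\nabla v_\lambda|^2\le CL$ already implies the $L^1$ bound, by inequality \eqref{young} below. Throughout, $n\ge3$, $m:=n-2$, and $\omega_m$ is the volume of the unit ball of $\R^m$. Our starting point is a counterpart of the compactness theorems of Lin--Rivi\`ere \cite{LR} and Bethuel--Brezis--Orlandi \cite{BBO} for the Ginzburg--Landau equations.

\begin{theorem}\label{asymp}
Let $(v_\lambda)$ be admissible on $\Omega$. Along a subsequence, there is a relatively closed, countably $m$-rectifiable set $\Sigma\subset\Omega$ such that
\[
\mu_\lambda:=\lambda e^{v_\lambda}dx\rightharpoonup\mu=\theta\,\Hm\res\Sigma,\qquad
\nu_\lambda:=\frac{|\nabla v_\lambda|^2}{L}\,dx\rightharpoonup\nu=\Theta\,\Hm\res\Sigma,
\]
with $\theta\le\Theta$. The measure $\nu$ has support $\Sigma$ and is the weight of a stationary rectifiable varifold. Moreover, $v_\lambda$ converges in $C^\infty_{\rm loc}(\Omega\setminus\Sigma)$, while $\sup_O\lambda e^{v_\lambda}\to\infty$ for every open set $O$ meeting $\Sigma$.
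\end{theorem}

The Li--Shafrir theorem then suggests the following question.

\begin{question}\label{q}
Does the mass density $\theta$ take values in $8\pi\N$? If not, which restrictions on $\theta$ and $\Theta$ replace quantization?
\end{question}

For Ginzburg--Landau vortices, the integrality question for the energy was answered by Pigati--Stern \cite{PS}, who found that the possible densities form the set $\{1\}\cup[2,\infty)$. We adapt their method to answer Question \ref{q}.

\subsection{Density bounds and failure of quantization}
For $\Theta\ge16\pi$, let
\[
\theta_-(\Theta):=\tfrac12\Big(\Theta-\sqrt{\Theta^2-16\pi\Theta}\Big)\in(4\pi,8\pi]
\]
be the smaller root of $\theta^2=\Theta(\theta-4\pi)$. Most of the paper is occupied by the proof of the next result.

\begin{theorem}\label{main}
In Theorem \ref{asymp}, at $\Hm$-a.e.\ point of $\Sigma$ we have $\Theta\ge16\pi$ and
\begin{equation}\label{bounds}
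\theta_-(\Theta)\le\theta\le8\pi\Big\lfloor\frac{\Theta}{16\pi}\Big\rfloor .
\end{equation}
\end{theorem}

The bound $\theta>4\pi$ is the analogue of the Brezis--Merle threshold. The upper bound in \eqref{bounds} immediately gives a criterion for quantization.

\begin{corollary}
We have $\nu\ge2\mu$, and $\theta\in8\pi\N$ almost everywhere on $\{\Theta=2\theta\}$. Also, $\theta\le8\pi$ almost everywhere on $\{\Theta<32\pi\}$.
\end{corollary}

We also obtain a regularity criterion with the optimal energy threshold.

\begin{corollary}
Given $\eta<16\pi\omega_m$ and $\Lambda>0$, there are $\lambda_0,C>0$ with the following property. If $v$ is a smooth solution of \eqref{eq} on $B_1$ with $\lambda\le\lambda_0$, $\int_{B_1}|v|\le\Lambda$ and $\int_{B_1}|\nabla v|^2\le\eta L$, then $|v(0)|\le C$.
\end{corollary}

Indeed, otherwise there is an admissible sequence with $0\in\Sigma$ and $\nu(B_1)\le\eta$. The density of a stationary varifold is upper semicontinuous, so Theorem \ref{main} and the monotonicity formula for varifolds give $\nu(B_1)\ge16\pi\omega_m$, a contradiction. The rescalings of $U_0$, viewed as functions on $\R^m\times\R^2$, show that the threshold cannot be raised.

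Our second main result shows that quantization fails in general.

\begin{theorem}\label{examples}
There is $\theta_0\in(4\pi,8\pi)$ such that, for all $n\ge3$ and $\theta\in(\theta_0,8\pi]$, there is an admissible sequence on $\R^n$ for which $\Sigma$ is an $m$-plane and the densities are the constants $\theta$ and $\Theta=\frac{\theta^2}{\theta-4\pi}$.
\end{theorem}

These examples satisfy $\theta=\theta_-(\Theta)$. Hence the lower bound in \eqref{bounds} is attained for all $\Theta$ in an interval $[16\pi,\Theta_0)$. In contrast with \cite{PS}, there is no gap above the least energy density.

\begin{remark}
We do not determine the best $\theta_0$, nor whether the upper bound in \eqref{bounds} is attained when $\Theta>16\pi$. We also do not know whether the $L^1$ bound in \eqref{adm} implies the energy bound.
\end{remark}

\subsection{Proof ideas}
Consider a filament along $\R^m\times\{0\}$ with mass density $\theta$ and core radius $\eps$. Outside the core, $v\approx\frac{\theta}{2\pi}\log(1/|w|)$, where $w\in\R^2$ is the normal variable. Since $\lambda e^v\approx\eps^{-2}$ in the core, one expects
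\[
L\approx\Big(\frac{\theta}{2\pi}-2\Big)\log\frac1\eps,\qquad \Theta L\approx\frac{\theta^2}{2\pi}\log\frac1\eps,
\qquad\text{so that}\qquad\Theta=\frac{\theta^2}{\theta-4\pi}.
\]
In the plane, the Pohozaev identity forces $\theta^2=8\pi\theta$. In higher dimension it gives only $\theta^2\le8\pi\theta$, and the deficit is the energy of the derivatives along the filament. This deficit has order one, so it disappears when the energy is divided by $L$.

The same loss of an identity is the central observation of \cite{PS}. There, the energy lost between two powers of the core size is computed from the degree, and the monotonicity formula turns this into an upper bound for the potential term. Here the mass plays the roles of both degree and potential. On a generic two-dimensional slice, we group the solution into clusters with masses $M_1,\dots,M_k$, and the argument of \cite{PS} leads to
\[
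\sum_jM_j^2\le8\pi\sum_jM_j
\]
on average over a range of scales. Thus the slice has mass at most $8\pi k$. Each cluster has energy density at least $16\pi$, which bounds $k$. The use of maximal functions and of Allard's constancy lemma to select slices also follows \cite{PS}.

The lower bounds need a different argument, because neither a degree nor a core size is given in advance. We follow the filament to smaller and smaller scales along a slice, until the rescaled parameter $\lambda$ is no longer polynomially small. A capacity estimate bounds the energy spent on the way, and it forces the mass ratio to be large at many scales. A covering lemma with asymptotically sharp constant transfers this information to $\theta$.

For Theorem \ref{examples} we blow down entire solutions which are periodic along the filament, as is done in \cite{PS} with the helical vortices of \cite{DDMR}. We obtain these solutions by bifurcation from $U_0$, following a method of Dancer \cite{Da}. Similar periodic equilibria have been computed numerically in astrophysics \cite{Cu}.

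\section{Preliminary estimates}

We usually omit the subscript $\lambda$, and we write $f:=\lambda e^v$. Let $\bar v(x,r)$ be the mean of $v$ on $\partial B_r(x)$, and set
\begin{gather*}
M(x,r):=\frac1{\omega_mr^m}\int_{B_r(x)}f,\qquad E(x,r):=\frac1{\omega_mr^m}\int_{B_r(x)}|\nabla v|^2,\\
\ell(x,r):=L+2\log(1/r)-\bar v(x,r).
\end{gather*}
The function $v(x+r\,\cdot)-\bar v(x,r)$ solves \eqref{eq} with parameter $e^{-\ell(x,r)}$. We use constantly that the stress tensor
\begin{equation}\label{stress}
T:=\Big(\tfrac12|\nabla v|^2-f\Big)I-\nabla v\otimes\nabla v
\end{equation}
is divergence free. Its consequences for $M$, $E$ and $\ell$ are collected in Lemma \ref{mono} of the appendix.

\subsection{Proof of Theorem \ref{asymp}}
Since $\int\phi f=-\int v\Delta\phi$ for test functions $\phi$, the measures $\mu_\lambda$ are locally bounded. Since $v$ is superharmonic and bounded in $L^1_{\rm loc}$, it is locally bounded below, and $\bar v(x,r)$ is bounded for fixed $r$. Along a subsequence, $\mu_\lambda\rightharpoonup\mu$, $\nu_\lambda\rightharpoonup\nu$, and $v_\lambda\to v_\infty$ in $L^1_{\rm loc}$. We may also assume that the sets
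\[
S:=\{v\ge L\}=\{f\ge1\}
\]
converge in the sense of Kuratowski to a relatively closed set $\Sigma$.

If $f$ is bounded on a ball along some subsequence, elliptic estimates bound $v$ on smaller balls. There $f=O(\lambda)$, and all derivatives of $v$ are bounded. This proves the last sentence of the theorem, and shows that $\mu$ and $\nu$ vanish off $\Sigma$.

Next let $x\in\Sigma$ and $0<\delta<r$, with $\bar B_{r+\delta}(x)\subset\Omega$. Let $y$ maximize $(\delta-|y-x|)^2f(y)$ on $\bar B_\delta(x)$, and put $\rho:=f(y)^{-1/2}$. The maximum diverges, so eventually $2\rho\le\delta-|y-x|$, and $f\le4\rho^{-2}$ on $B_\rho(y)$. Hence $M(y,s)\le C(s/\rho)^2$ for $s\le\rho$, and \eqref{flux} gives
\[
\ell(y,\rho)=v(y)-\bar v(y,\rho)\le C .
\]
The quantity $\frac12E-M-4\pi\ell$ is nondecreasing in the radius. Therefore
\[
\tfrac12E(y,r)\ge4\pi\ell(y,r)-C\ge4\pi L-C(r).
\]
Letting $\lambda\to0$ and then $\delta\to0$, we get $\nu(\bar B_r(x))\ge8\pi\omega_mr^m$. In particular, $\nu$ has support $\Sigma$, and $\Hm\res\Sigma\le C\nu$.

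Since $\mu_\lambda/L\to0$, the measures $\frac2LT\,dx$ have the same limit as
\[
\Big(I-2\,\frac{\nabla v\otimes\nabla v}{|\nabla v|^2}\Big)\nu_\lambda .
\]
After passing to a further subsequence, this limit is a divergence-free measure $A\nu$, where $A$ is symmetric, $-I\le A\le I$, and $\tr A=m$. By Theorem \ref{AS}, $\nu=\Theta\,\Hm\res\Sigma$ is the weight of a stationary rectifiable varifold.

Finally, $(L-v)f=(L-v)e^{-(L-v)}\le1$, that is,
\begin{equation}\label{young}
Lf\le vf+1 .
\end{equation}
For a test function $\phi\ge0$ we have $\int\phi vf=\int\phi|\nabla v|^2-\frac12\int v^2\Delta\phi$. On a ball, $\|v\|_{L^2}^2\le\delta\|\nabla v\|_{L^2}^2+C_\delta\|v\|_{L^1}^2$ for every $\delta>0$, so the last integral is $o(L)$. Dividing by $L$ and using \eqref{young}, we obtain $\mu\le\nu$. \qed

\subsection{Additional bounds in the flat case}
Write $x=(\xi,w)\in\R^m\times\R^2$ and $P:=\R^m\times\{0\}$. Balls in $\R^m$ and $\R^2$ are denoted by $B^m_r$ and $D_r$. We call an admissible sequence on $B_{10}$ \emph{flat} if $\mu=\theta\,\Hm\res P$ and $\nu=\Theta\,\Hm\res P$, with constants $\theta\ge0$ and $\Theta>0$.

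\begin{lemma}\label{reduce}
In Theorem \ref{asymp}, for $\Hm$-a.e.\ $x_0\in\Sigma$ there is a flat sequence with densities $\theta(x_0)$ and $\Theta(x_0)$.
\end{lemma}

\begin{proof}
For almost every $x_0$, after a rotation, the measures $r^{-m}\mu(x_0+r\,\cdot)$ and $r^{-m}\nu(x_0+r\,\cdot)$ converge as $r\to0$ to $\theta(x_0)\Hm\res P$ and $\Theta(x_0)\Hm\res P$. In particular, $\mu(B_r(x_0))\le Cr^m$. Let $c_r$ be the mean of $v_\infty$ on $B_r(x_0)$. By Lemma \ref{grad} and the Poincar\'e inequality, $v_\infty(x_0+r\,\cdot)-c_r$ is bounded in $L^1(B_{10})$ as $r\to0$.

The function $v_\lambda(x_0+r\,\cdot)-c_r$ solves \eqref{eq} with parameter $\lambda r^2e^{c_r}$. For fixed $r$, the logarithm of this parameter is $-L+O(1)$. It suffices to let $r=r_\lambda\to0$ slowly enough.
\end{proof}

Until the end of Section \ref{sec.upper} we fix a flat sequence. Constants $C$ may depend on the sequence, but not on $\lambda$. Set
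\[
F(\xi):=\frac1L\int_{D_1}|\nabla v(\xi,w)|^2\,dw .
\]

\begin{lemma}\label{const}
We have $\int_{B_8}|\nabla_\xi v|^2=o(L)$, and $F\to\Theta$ in $L^1(B_2^m)$.
\end{lemma}

\begin{proof}
Test the divergence-free measure $A\nu$ with the fields $w_j\phi\,e$, where $\phi$ is a test function and $e\in\R^n$. This shows that $A$ annihilates $P^\perp$. As $A\le I$ and $\tr A=m$, the matrix $A$ is the projection onto $P$. The first claim follows from $A_{ii}=1$ for $i\le m$.

Take $\chi\in C_c^\infty(D_1)$ with $0\le\chi\le1$ and $\chi=1$ on $D_{1/2}$, and let $F_\chi:=\frac1L\int\chi|\nabla v|^2dw$. Test \eqref{stress} with $\phi(\xi)\chi(w)e_i$, for $i\le m$ and $\phi\in C^1_c(B^m_3)$. By the first claim,
\[
\frac12\int F_\chi\,\partial_i\phi=\frac1L\int\big(\partial_iv\,\nabla v\cdot\nabla(\phi\chi)+f\chi\,\partial_i\phi\big)=o(1)\|\phi\|_{C^1}.
\]
Since $F_\chi\rightharpoonup\Theta$, Theorem \ref{allard} gives $F_\chi\to\Theta$ in $L^1(B_2^m)$. Finally, $F-F_\chi\to0$ uniformly, because $\nabla v$ is bounded away from $P$.
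\end{proof}

Consider the tubes $C_r(\xi):=B_r^m(\xi)\times D_1$ and the quantity
\[
Q(\xi,s):=s^{-m}\int_{C_s(\xi)}|\nabla_\xi v|^2\min\Big\{s|\nabla v|,\frac1{s|\nabla v|}\Big\}.
\]
Fix a large integer $K$, and a sequence $\delta_\lambda\to0$ to be chosen. Constants $C_K$ may depend also on $K$, while constants $C$ do not.

\begin{definition}
A point $\xi\in B_1^m$ is a \emph{good slice}, written $\xi\in G$, if for all $0<r\le1$
\begin{align}
&\int_{C_r(\xi)}|\nabla_\xi v|^2\le\delta_\lambda Lr^m,\qquad \mu_\lambda(C_r(\xi))\le Kr^m,\label{g1}\\
&\Big|\frac1{\omega_mr^m}\int_{C_r(\xi)}|\nabla v|^2-\Theta L\Big|\le\delta_\lambda L,\label{g2}
\end{align}
and in addition
\begin{equation}\label{g3}
\int_0^1Q(\xi,s)\,\frac{ds}s\le\delta_\lambda L .
\end{equation}
\end{definition}

If $\delta_\lambda\to0$ slowly enough, then
\begin{equation}\label{many}
\limsup_{\lambda\to0}|B_1^m\setminus G|\le C/K .
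\end{equation}
For \eqref{g1} and \eqref{g2}, this follows from Lemma \ref{const} and the weak $(1,1)$ bound for the maximal function. For \eqref{g3}, note that $\int_0^\infty\min\{t,1/t\}\frac{dt}t=2$. By Fubini's theorem, the integral over $\xi\in B_1^m$ of the left-hand side is at most $2\omega_m\int_{B_8}|\nabla_\xi v|^2=o(L)$.

From now on, $o(\cdot)$ refers to $\lambda\to0$ with $K$ fixed. It is uniform over the good slices and the scales considered. To prove such uniform statements, we take arbitrary sequences of slices and scales and pass to subsequences.

A pair $(y,s)$, with $y=(\xi',w)$, is \emph{attached} to $\xi$ if $|w|\le1$ and $|\xi'-\xi|\le s\le1$. Recall that $v$ is bounded in $C^1$ away from $P$. So if $\xi\in G$ and $s\le t\le1$, then \eqref{g1}, \eqref{g2} and Lemma \ref{grad} give
\begin{equation}\label{att}
\begin{gathered}
M(y,t)\le CK,\qquad E(y,t)\le CL,\\
\int_{B_t(y)}|\nabla_\xi v|^2\le o(L)\,t^m,\qquad\int_{B_t(y)}|\nabla v|\le CKt^{n-1}.
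\end{gathered}
\end{equation}

\begin{lemma}\label{blow}
Fix $\eta>0$. Let $(y,s)$, depending on $\lambda$, be attached to a good slice, with $s\to0$ and $\ell(y,s)\ge\eta L$. Then the \emph{blow-ups}
\[
\tilde v(x):=v(y+sx)-\bar v(y,s)
\]
form an admissible sequence on every ball of $\R^n$. Denote by $\tilde v_\infty,\tilde\mu,\tilde\nu,\tilde\Sigma$ the limits given by Theorem \ref{asymp} along a subsequence. Then $\tilde\nu$ and $\tilde\Sigma$ are invariant under translations along $P$, and $\int_{B_R}|\nabla\tilde v_\infty|\le CKR^{n-1}$ for $R\ge1$.
\end{lemma}

\begin{proof}
The parameter of $\tilde v$ is $e^{-\tilde L}$, with $\tilde L=\ell(y,s)\ge\eta L$, and $\tilde v$ has mean zero on $\partial B_1$. Admissibility and the gradient bound therefore follow from \eqref{att}. Also, $\int_{B_R}|\nabla_\xi\tilde v|^2=o(\tilde L)$ for each $R$. Hence the limit stress $\tilde A\tilde\nu$ satisfies $\tilde Ae_i=e_i$ for $i\le m$. Since it is divergence free, $\partial_i\tilde\nu=0$.
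\end{proof}

The next lemma moves a concentration point closer to a good slice.

\begin{lemma}\label{prop}
Fix $\eta,\tau\in(0,1)$. For $\lambda$ small, the following holds. Let $(y,s)$ be attached to $\xi\in G$, with $y=(\xi',w)$, and suppose that
\[
\ell(y,s)\ge\eta L,\qquad v(y)-\bar v(y,s)\ge\eta L .
\]
Then there is $y'\in B_{\tau s}((\xi,w))$ with $f(y')\ge(\tau s)^{-2}$.
\end{lemma}

\begin{proof}
Suppose that the conclusion fails along a sequence. If $s$ stays away from zero, then $v(y)\to\infty$, so $w\to0$. This contradicts the last assertion of Theorem \ref{asymp}.

If $s\to0$, consider the blow-ups at $(y,s)$. Since $\tilde v(0)\to\infty$, we have $0\in\tilde\Sigma$, and so $P\subseteq\tilde\Sigma$. The point $(\xi,w)$ corresponds to $((\xi-\xi')/s,0)\in P\cap\bar B_1$. By Theorem \ref{asymp}, the supremum of $s^2f$ on $B_{\tau s}((\xi,w))$ diverges, again a contradiction.
\end{proof}

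\section{Lower bounds for the densities}

We now follow the concentration set along a good slice until $\ell$ becomes small.

\begin{proposition}\label{descent}
Fix $\eta\in(0,\frac14)$ and put $b:=1-2\eta$. For $\lambda$ small and every $\xi\in G$, there are $x=(\xi,w)$ with $|w|\le\frac16$, and $r=e^{-hL}\le\frac18$, such that
\begin{equation}\label{desc}
\frac{2\pi(b+2h)^2}{h}\le\Theta+\eta,\qquad
\int_r^1M(x,s)\,\frac{ds}s\ge2\pi(b+2h)L .
\end{equation}
\end{proposition}

\begin{proof}
Let $s_j:=\frac18 4^{-j}$. We construct points $y_j=(\xi_j,w_j)$ with $|\xi_j-\xi|\le s_j$ and $f(y_j)\ge s_j^{-2}$. Theorem \ref{asymp} provides $y_0\in B_{s_0}((\xi,0))$, uniformly in $\xi$.

The inequality $f(y_j)\ge s_j^{-2}$ says that $v(y_j)-\bar v(y_j,s_j)\ge\ell(y_j,s_j)$. So whenever $\ell(y_j,s_j)\ge\eta L$, Lemma \ref{prop} with $\tau=\frac14$ provides $y_{j+1}\in B_{s_{j+1}}((\xi,w_j))$. All these points satisfy $|w_j|\le\sum_is_i=\frac16$.

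For fixed $\lambda$ the function $f$ is bounded on $\bar B_2$, so the construction stops. Thus $\ell(y_J,s_J)<\eta L$ for some $J$. Set $r:=s_J$ and $x:=(\xi,w_J)$. For $z\in\bar B_r(x)$, superharmonicity, the Poincar\'e inequality and \eqref{att} give
\begin{equation}\label{height}
v(z)\ge\fint_{B_r(z)}v\ge\bar v(y_J,r)-C_K\ge(1-\eta)L+2\log(1/r)-C_K .
\end{equation}
On the other hand, $|v|\le C$ on $\{\xi\}\times\partial D_{1/2}(w_J)$. So in this slice, $v$ drops by at least $(b+2h)L$ along every ray across the annulus $D_{1/2}(w_J)\setminus D_r(w_J)$. By Cauchy--Schwarz,
\[
LF(\xi)\ge\frac{2\pi(b+2h)^2L^2}{\log(1/2r)}\ge\frac{2\pi(b+2h)^2}{h}\,L .
\]
Letting the radius tend to zero in \eqref{g2} gives $F(\xi)\le\Theta+\delta_\lambda$. This proves the first inequality. By \eqref{flux}, the integral in \eqref{desc} equals $2\pi(\bar v(x,r)-\bar v(x,1))$, so the second inequality follows from \eqref{height}.
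\end{proof}

\begin{proposition}\label{lower}
Every flat sequence satisfies $\Theta\ge16\pi$ and $\theta\ge\theta_-(\Theta)$.
\end{proposition}

\begin{proof}
For $K$ large, $G$ is nonempty. Since $(b+2h)^2\ge8bh$, Proposition \ref{descent} gives $\Theta+\eta\ge16\pi(1-2\eta)$. Letting $\eta\to0$, we get $\Theta\ge16\pi$.

Now fix $0<\alpha<\theta_-(\Theta)$. Choose $\eta$ so small that $\alpha':=\theta_-((\Theta+\eta)/b)>\alpha$. For $\xi\in G$, take $x,r,h$ as in Proposition \ref{descent}, and let $\sigma:=2\pi(b+2h)/h>4\pi$. The first inequality in \eqref{desc} reads
\[
\frac{b\,\sigma^2}{\sigma-4\pi}\le\Theta+\eta ,
\]
so $\sigma\ge\alpha'$. It also gives $h\ge2\pi b^2/(\Theta+\eta)$.

By the second inequality, the average of $M(x,s)$ over $[r,1]$ with respect to $ds/s$ is at least $\alpha'$. Since $M(x,s)\le CK$, the set of $s\in[r,1]$ with $M(x,s)\ge\alpha$ has $ds/s$-measure at least $cL$. Here $c>0$ is independent of $\lambda$ and $\xi$.

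Fix $s_*\in(0,\frac12)$, and let $g$ be the projection of $\mu_\lambda\res(B_2^m\times D_1)$ onto $\R^m$. For $s\le s_*$ we have $B_s(x)\subset C_s(\xi)$. Consequently, for each $\xi\in G$, the inequality
\[
g(B_s^m(\xi))\ge\alpha\,\omega_ms^m
\]
holds for radii $s\le s_*$ in at least $c'L$ different dyadic intervals. Lemma \ref{cover} yields $g(B^m_{1+s_*})\ge\alpha(|G|-o(1))$. In the limit, by \eqref{many},
\[
\theta\,\omega_m(1+s_*)^m\ge\alpha\,(\omega_m-C/K).
\]
We conclude by letting $s_*\to0$, $K\to\infty$ and $\alpha\to\theta_-(\Theta)$.
\end{proof}

By Lemma \ref{reduce}, the lower bounds of Theorem \ref{main} now hold for every admissible sequence. In particular, we may apply them to blow-ups.

\section{From an energy identity to the mass bound}\label{sec.upper}

Let $N:=\lfloor\Theta/16\pi\rfloor\ge1$. In this section we prove that $\theta\le8\pi N$. Fix $\eta\in(0,\frac12]$ such that
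\begin{equation}\label{eta}
16\pi(1-\eta)(N+1)>\Theta .
\end{equation}
We first show that a range of polynomial scales is free of cores, and that at these scales a small set of slices carries little mass.

\begin{lemma}\label{unif}
There is $a>0$ such that the following holds for $\lambda$ small, with $\rho:=\lambda^a$. For all $y\in\bar B_4$ and $s\in[\rho,1]$,
\begin{equation}\label{mean}
\bar v(y,s)\le\fint_{B_s(y)}v\le\eta L,\qquad\text{and so}\qquad(1-\eta)L\le\ell(y,s)\le CL .
\end{equation}
Moreover, for all measurable $Z\subseteq B_1^m$ and $s\in[\rho,\frac14]$,
\begin{equation}\label{equi}
\int_Zs^{-m}\mu_\lambda(C_s(\xi))\,d\xi\le C|Z|+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $I(s):=\int_s^1M(y,t)^2\frac{dt}t$. Integrating \eqref{monoE} and using $2M\le\frac{M^2}{4\pi}+4\pi$, we find
\[
\frac{I(s)}{4\pi}\le\tfrac12E(y,1)+M(y,s)+4\pi\log(1/s).
\]
For $s\le\frac12$ we have $M(y,s)\le2^mM(y,t)$ on $[s,2s]$, so that $M(y,s)\le CI(s)^{1/2}$. Thus $I(s)\le C(L+\log(1/s))$. By \eqref{flux} and Cauchy--Schwarz, for all $s\le1$,
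\[
\bar v(y,s)\le C+C\sqrt{L\log(1/s)}+C\log(1/s).
\]
Averaging over radii, the mean of $v$ on $B_s(y)$ is at most $C\sqrt L+C(\sqrt a+a)L$ for $s\ge\lambda^a$. For $a$ small this proves \eqref{mean}; the upper bound on $\ell$ follows from $v\ge-C$.

Let $u:=(v-L/2)_+$ and $s\in[\rho,\frac14]$. By \eqref{mean} and the Poincar\'e inequality, $\int_{B_{2s}(y)}u^2\le Cs^2\int_{B_{2s}(y)}|\nabla v|^2$. Testing \eqref{eq} with $u$ times a cutoff function gives
\[
\int_{B_s(y)}uf\le C\int_{B_{2s}(y)}|\nabla v|^2 .
\]
We also have the pointwise bound $f\le1+\frac2Luf$. Cover $B^m_s(\xi)\times D_{1/2}$ by balls $B_s(y)$ centered in this set, whose doubles have bounded overlap. On the rest of the tube, $f\le1$. We obtain
\[
s^{-m}\mu_\lambda(C_s(\xi))\le C+C\fint_{B^m_{3s}(\xi)}F .
\]
Now \eqref{equi} follows from Lemma \ref{const}.
\end{proof}

For $\xi\in G$, recalling that $S=\{v\ge L\}$, define
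\[
\mathcal A(\xi):=\{w\in D_1:(\xi',w)\in S\text{ for some }|\xi'-\xi|\le\rho\},\qquad d(w):=\dist(w,\mathcal A(\xi)).
\]
By Theorem \ref{asymp}, $\mathcal A(\xi)$ is a compact subset of a disc of radius $o(1)$ about the origin.

\begin{lemma}\label{struct}
For $\lambda$ small and $\xi\in G$, the following hold.
\begin{enumerate}
\item[(i)] The set $\mathcal A(\xi)$ is nonempty, and $d(w)\le o(1)|\xi'-\xi|$ for all $(\xi',w)\in S\cap C_1(\xi)$.
\item[(ii)] The set $\mathcal A(\xi)$ is covered by at most $N$ discs of radius $2\rho$ centered in $\mathcal A(\xi)$.
\item[(iii)] At each $(\xi',w)\in C_1(\xi)$ with $d=d(w)\ge\rho$ and $|\xi'-\xi|\le2d$, we have
\[
f\le C_K\lambda^{1/2},\qquad|\nabla v|\le C_K/d,\qquad|\nabla^2v|\le C_K/d^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix $\tau\in(0,\frac12)$. Let $y=(\xi',w)\in S\cap C_1(\xi)$, with $s:=|\xi'-\xi|>\rho$. By \eqref{mean}, both $\ell(y,s)$ and $v(y)-\bar v(y,s)$ are at least $L/2$. So Lemma \ref{prop} gives a point of $S$ in $B_{\tau s}((\xi,w))$. Repeat this until the first component is within $\rho$ of $\xi$. The second component moves by at most $2\tau s$ in total, so $d(w)\le2\tau s$. Since $S\cap C_1(\xi)\neq\emptyset$ for $\lambda$ small, this also shows that $\mathcal A(\xi)\neq\emptyset$.

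(ii) Let $w\in\mathcal A(\xi)$, and blow up at $((\xi,w),\rho)$. At some point of $P\cap\bar B_1$ we have $\tilde v\ge L/2$. Hence $\tilde\Sigma$ meets $P$, and so contains it. The lower bound already proved gives $\tilde\nu(B_1)\ge16\pi\omega_m$. In view of \eqref{mean},
\[
E((\xi,w),\rho)\ge16\pi(1-\eta)L-o(L).
\]
If $N+1$ points of $\mathcal A(\xi)$ had mutual distances at least $2\rho$, the corresponding balls of radius $\rho$ would be disjoint subsets of $C_\rho(\xi)$. This contradicts \eqref{g2} and \eqref{eta}.

(iii) If $d\ge\frac18$, the point stays away from $P$, and we use Theorem \ref{asymp}. Otherwise, by (i), the ball $B_{d/2}((\xi',w))$ misses $S$, so $f\le1$ on it. This ball lies in $B_{3d}((\xi,w))$, where \eqref{att} and \eqref{mean} apply. Interior estimates give $|\nabla v|\le C_K/d$ and $v\le L/2+C_K$ on $B_{d/4}((\xi',w))$. This yields the bound on $f$. The bound on $\nabla^2v$ follows from $\nabla f=f\nabla v$.
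\end{proof}

Next we select a range of scales in which, on most slices, no two clusters merge. Let $\gamma:=a/(6K)$, and consider the intervals
\[
I_i:=[\lambda^{3i\gamma},\lambda^{3(i-1)\gamma}],\qquad i=1,\dots,K .
\]
Their lengths are much larger than $\rho$. By Lemma \ref{struct}(ii), the distances between points of $\mathcal A(\xi)$ lie in at most $N^2$ intervals of length $8\rho$. So they meet at most $2N^2$ of the $I_i$. By Fubini's theorem and \eqref{many}, there are an index $i$ and a set $G'\subseteq G$ with
\begin{equation}\label{Gprime}
\limsup_{\lambda\to0}|B_1^m\setminus G'|\le C/K,
\end{equation}
such that, for $\xi\in G'$, no two points of $\mathcal A(\xi)$ have distance in $I_i$. Put
\[
r_1:=\lambda^{(3i-2)\gamma},\qquad r_2:=\lambda^{(3i-1)\gamma}.
\]

For $\xi\in G'$, the set $\mathcal A(\xi)$ splits into $k\le N$ clusters. They have diameter less than $\lambda^\gamma r_2$ and mutual distance greater than $\lambda^{-\gamma}r_1$. Choose a point $w_j$ in each cluster, and write $x_j:=(\xi,w_j)$ and $M_j(s):=M(x_j,s)$.

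Consider a blow-up at $(x_j,s)$ with $s\in[r_2,r_1]$. By Lemma \ref{struct}(i) and the separation of the clusters, $\tilde\Sigma\subseteq P$. Thus $\tilde\nu$ is a multiple of $\Hm\res P$, and $\tilde\mu\le\tilde\nu$. Neither measure charges the closure of $(B_1^m\times D_1)\setminus B_1$. It follows that, uniformly for $s\in[r_2,r_1]$,
\begin{equation}\label{cyl}
\begin{aligned}
\frac1{\omega_ms^m}\int_{B^m_s(\xi)\times D_s(w_j)}|\nabla v|^2&=E(x_j,s)+o(L),\\
\frac1{\omega_ms^m}\int_{B^m_s(\xi)\times D_s(w_j)}f&=M_j(s)+o(1).
\end{aligned}
\end{equation}

We can now compute the energy lost between the radii $r_1$ and $r_2$.

\begin{proposition}\label{ident}
For $\xi\in G'$,
\[
\sum_{j=1}^k\big(E(x_j,r_1)-E(x_j,r_2)\big)=\sum_{j=1}^k\int_{r_2}^{r_1}\frac{M_j(s)^2}{2\pi}\,\frac{ds}s+o(L).
\]
\end{proposition}

\begin{proof}
Let $r\in\{r_1,r_2\}$ and $O_r:=D_1\setminus\bigcup_jD_r(w_j)$. On $O_r$ we have $d\ge r/2$. For $|\xi'-\xi|\le r$, parts (iii) and (ii) of Lemma \ref{struct} give
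\[
\int_{O_r}\big||\nabla v(\xi',w)|^2-|\nabla v(\xi,w)|^2\big|\,dw\le C_K\int_{O_r}\frac r{d(w)^3}\,dw\le C_K .
\]
Together with \eqref{g2} and \eqref{cyl}, this yields
\[
\Theta L=\sum_jE(x_j,r)+\int_{O_r}|\nabla v(\xi,w)|^2\,dw+o(L).
\]
Subtracting the identities for the two radii, we get
\begin{equation}\label{drop}
\sum_j\big(E(x_j,r_1)-E(x_j,r_2)\big)=\sum_j\int_{r_2}^{r_1}e_j(s)\,\frac{ds}s+o(L),
\end{equation}
where $e_j(s):=s\int_{\partial D_s(w_j)}|\nabla v(\xi,\cdot)|^2$.

We claim that $e_j(s)-M_j(s)^2/2\pi\to0$ along any sequence with $s\in[r_2,r_1]$ and $Q(\xi,s)\to0$. To see this, blow up at $(x_j,s)$. The convergence is smooth off $P$, and $\tilde v_\infty$ is harmonic there. Since $Q(\xi,s)\to0$, we have $\nabla_\xi\tilde v_\infty=0$ on $B_1^m\times(D_1\setminus\{0\})$. By analyticity, $\tilde v_\infty$ depends only on $w$.

Therefore $\tilde\mu=-\Delta\tilde v_\infty=g\,\Hm\res P$ for a constant $g$, and $\tilde v_\infty+\frac g{2\pi}\log|w|$ is harmonic on $\R^n$. It is constant, by the gradient bound in Lemma \ref{blow}. Hence $M_j(s)\to g$ and $e_j(s)\to g^2/2\pi$, as claimed.

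By \eqref{g3}, the set of $s$ with $Q(\xi,s)>\delta_\lambda^{1/2}$ has $ds/s$-measure $o(L)$. Also, $e_j$ and $M_j$ are bounded by $C_K$. So the claim allows us to replace $e_j$ by $M_j^2/2\pi$ in \eqref{drop}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{reduce} and Proposition \ref{lower}, it remains to show that $\theta\le8\pi N$ for our flat sequence. Let $\xi\in G'$. Since $M_j\le CK$, the monotonicity formula \eqref{monoE} gives
\[
\tfrac12\big(E(x_j,r_1)-E(x_j,r_2)\big)\ge\int_{r_2}^{r_1}\Big(\frac{M_j^2}{2\pi}-2M_j\Big)\frac{ds}s-CK .
\]
Summing over $j$ and comparing with Proposition \ref{ident}, we obtain
\[
\sum_{j=1}^k\int_{r_2}^{r_1}\big(M_j^2-8\pi M_j\big)\frac{ds}s\le o(L).
\]
Now $M_j^2-8\pi M_j\ge8\pi(M_j-8\pi)$. Moreover, by \eqref{cyl} and Lemma \ref{struct}(iii),
\[
\frac{\mu_\lambda(C_s(\xi))}{\omega_ms^m}=\sum_jM_j(s)+o(1).
\]
Since $\log(r_1/r_2)=\gamma L$ and $k\le N$, we conclude that
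\[
\frac1{\gamma L}\int_{r_2}^{r_1}\frac{\mu_\lambda(C_s(\xi))}{\omega_ms^m}\,\frac{ds}s\le8\pi N+o(1)\qquad\text{for }\xi\in G'.
\]

We integrate the left-hand side over all $\xi\in B_1^m$, using \eqref{equi} and \eqref{Gprime} on the complement of $G'$. The integral is at least $\mu_\lambda(B^m_{1-r_1}\times D_1)=\theta\omega_m+o(1)$. Hence $\theta\le8\pi N+C/K$, and we let $K\to\infty$.
\end{proof}

\section{Solutions concentrating with prescribed mass}

Let $S^1=\R/2\pi\mathbb Z$, and denote by $\langle\cdot\rangle$ the average over $t\in S^1$. We look for solutions $U(w,t)$, radial in $w\in\R^2$, of
\begin{equation}\label{per}
-\Delta_wU-\kappa^2\partial_t^2U=e^U\qquad\text{on }\R^2\times S^1 .
\end{equation}

\begin{proposition}\label{periodic}
There is $\theta_0\in(4\pi,8\pi)$ with the following property. For every $\theta\in(\theta_0,8\pi]$, there are $\kappa>0$ and a smooth solution $U=a(|w|)+\psi(w,t)$ of \eqref{per} such that $\psi\in H^2(\R^2\times S^1)$, $\langle\psi\rangle=0$, and
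\begin{equation}\label{tail}
\int_{\R^2}\langle e^U\rangle\,dw=\theta,\qquad a(r)=-\frac\theta{2\pi}\log(1+r)+O(1),\qquad\lim_{r\to\infty}ra'(r)=-\frac\theta{2\pi}.
\end{equation}
\end{proposition}

\begin{proof}
With $q:=\langle e^\psi\rangle$, equation \eqref{per} is equivalent to the system
\begin{equation}\label{sys}
-\Delta_wa=qe^a,\qquad\Delta_w\psi+\kappa^2\partial_t^2\psi+e^a(e^\psi-q)=0 .
\end{equation}

\emph{Step 1: the radial equation.} Let $X$ and $Y$ be the Banach spaces of continuous functions on $[0,\infty)$ with norms
\[
\|b\|_X=\sup_r\frac{|b(r)|}{\log(2+r)},\qquad\|g\|_Y=\sup_r\,(2+r)^3|g(r)| .
\]
The operator $Vg(r):=\int_0^rs\log(r/s)g(s)\,ds$ satisfies $\Delta_wVg=g$. It is bounded from $Y$ to $X$, because
\[
\log(r/s)\le(1+2|\log s|)\log(2+r).
\]
We have $e^{U_0}\le C(2+r)^{-4}$ and $\log^j(2+r)/j!\le2+r$. So the exponential series shows that $b\mapsto e^{U_0+b}$ is analytic from the open unit ball of $X$ to $Y$. Hence
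\[
\Phi(b,q):=b+V\big(e^{U_0}(qe^b-1)\big)
\]
is analytic near $(0,1)\in X\times C_b([0,\infty))$, with values in $X$, and $\Phi(0,1)=0$.

Its derivative in $b$ at this point is $I+Ve^{U_0}$. We have
\[
\frac{|V(e^{U_0}b)(r)|}{\log(2+r)}\le\int_0^rp(s)\frac{|b(s)|}{\log(2+s)}\,ds,\qquad p(s):=s(1+2|\log s|)\log(2+s)e^{U_0(s)} .
\]
As $p\in L^1$, the $j$-th power of $Ve^{U_0}$ has norm at most $\|p\|_{L^1}^j/j!$. So the derivative is invertible. The implicit function theorem gives an analytic map $q\mapsto b[q]$ near $q=1$, with $b[1]=0$ and $\Phi(b[q],q)=0$.

The function $a:=U_0+b[q]$ solves the first equation in \eqref{sys}, and $q\mapsto e^a\in Y$ is analytic. Since $a=\log8-V(qe^a)$, the asymptotics in \eqref{tail} hold with $\theta:=\int_{\R^2}qe^a\,dw$. This number depends continuously on $q$, and equals $8\pi$ for $q=1$.

\emph{Step 2: bifurcation.} Let $Z^2\subset H^2(\R^2\times S^1)$ and $Z^0\subset L^2(\R^2\times S^1)$ be the subspaces of functions which are radial in $w$, even in $t$, and satisfy $\langle\psi\rangle=0$. We have $H^2\subset C_b$ in dimension three, and $Y\subset L^2(\R^2)$. So the left-hand side of the second equation in \eqref{sys}, with $a$ given by Step 1, defines an analytic map $\Psi(\kappa,\psi)\in Z^0$ for $\kappa>0$ and small $\psi\in Z^2$. It satisfies
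\[
\Psi(\kappa,0)=0,\qquad D_\psi\Psi(\kappa,0)=\Delta_w+\kappa^2\partial_t^2+e^{U_0}.
\]
On functions with zero mean in $t$, the operator $\Delta_w+\kappa^2\partial_t^2:Z^2\to Z^0$ is invertible, and multiplication by $e^{U_0}$ is compact. So $D_\psi\Psi(\kappa,0)$ is Fredholm of index zero. It is also symmetric.

The operator $-\Delta_w-e^{U_0}$ on $\R^2$ has essential spectrum $[0,\infty)$. Its quadratic form is negative on a logarithmic cutoff of the constant $1$. So it has a simple lowest eigenvalue $-\kappa_0^2<0$, with a positive radial eigenfunction $\phi_0$.

Expanding in the modes $\cos jt$, $j\ge1$, we see that the kernel of $D_\psi\Psi(\kappa_0,0)$ is spanned by $\phi_0\cos t$. Its range is the orthogonal complement of this function, and does not contain
\[
\partial_\kappa D_\psi\Psi(\kappa_0,0)[\phi_0\cos t]=-2\kappa_0\phi_0\cos t .
\]
These are the hypotheses of the Crandall--Rabinowitz theorem \cite[Theorem 1.7]{CR}. It gives a continuous curve $(\kappa_\tau,\psi_\tau)$ of zeros of $\Psi$, starting at $(\kappa_0,0)$ for $\tau=0$, with $\psi_\tau=\tau\phi_0\cos t+o(\tau)$. The corresponding functions $U$ are locally bounded, hence smooth.

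\emph{Step 3: the mass.} The function $U(w,\kappa t)$ solves \eqref{eq} on $\R^3$ with $\lambda=1$. Test its stress tensor over one period with the field $\chi(|w|/R)\,w$, where $\chi$ is a cutoff function equal to $1$ near zero. With $r=|w|$, this gives
\[
\int_{\R^2}\chi\,\big\langle\kappa^2U_t^2-2e^U\big\rangle\,dw+\int_{\R^2}\frac rR\,\chi'\,\Big\langle\tfrac12\kappa^2U_t^2-\tfrac12U_r^2-e^U\Big\rangle\,dw=0 .
\]
Here $U_t=\psi_t$ and $\langle U_r^2\rangle=(a')^2+\langle\psi_r^2\rangle$. By \eqref{tail} and $\psi\in H^1$, the second integral tends to $\theta^2/4\pi$ as $R\to\infty$. Therefore
\[
\kappa^2\int_{\R^2}\langle\psi_t^2\rangle\,dw=\frac{\theta(8\pi-\theta)}{4\pi}.
\]
For small $\tau\neq0$ the left-hand side is positive, so $\theta<8\pi$. As $\theta$ is continuous in $\tau$ and equals $8\pi$ at $\tau=0$, it takes every value in some interval $(\theta_0,8\pi]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
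Take $U$ and $\kappa$ from Proposition \ref{periodic}. For $\eps\to0$, set
\[
v(\xi,w):=U\Big(\frac w\eps,\frac{\kappa\xi_1}\eps\Big)+\frac\theta{2\pi}\log\frac1\eps .
\]
This solves \eqref{eq} on $\R^n$ with $\lambda=\eps^{\theta/2\pi-2}$, which tends to zero because $\theta>4\pi$. By \eqref{tail}, $v=-\frac\theta{2\pi}\log(\eps+|w|)+O(1)$. So $v$ is bounded in $L^1_{\rm loc}$.

The period in $\xi_1$ tends to zero. For each fixed $R>0$, averaging over a period and using \eqref{tail} and $\psi\in H^1$, we get
\[
\int_{D_R}\langle\lambda e^v\rangle\,dw\to\theta,\qquad
\int_{D_R}\langle|\nabla v|^2\rangle\,dw=\Big(\frac{\theta^2}{2\pi}+o(1)\Big)\log\frac1\eps .
\]
Since $L=(\frac\theta{2\pi}-2)\log(1/\eps)$, the sequence is admissible. As $R$ is arbitrary, $\mu=\theta\,\Hm\res P$ and $\nu=\frac{\theta^2}{\theta-4\pi}\Hm\res P$.
\end{proof}

\appendix
\section{Auxiliary results}

The following monotonicity formula is known. It is the exponential analogue of Pacard's formula \cite{Pa}; see \cite{DL,Wa}. We include the short proof, in our normalization.

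\begin{lemma}\label{mono}
For a smooth solution of \eqref{eq} and a fixed center,
\begin{gather}
r\partial_r\bar v=-\frac M{2\pi},\qquad r\partial_r\ell=\frac M{2\pi}-2,\label{flux}\\
r\partial_r\Big(\tfrac12E-M\Big)\ge\frac{M^2}{2\pi}-2M .\label{monoE}
\end{gather}
In particular, $r\partial_r(\frac12E-M-4\pi\ell)\ge\frac1{2\pi}(M-4\pi)^2\ge0$.
\end{lemma}

\begin{proof}
Take the center to be the origin. The identities \eqref{flux} follow from the divergence theorem and $n\omega_n=2\pi\omega_m$. Applying the divergence theorem to the field $Tx$ gives
\[
r\partial_r\Big(\tfrac12E-M\Big)=\frac1{\omega_mr^{m-1}}\int_{\partial B_r}(\partial_rv)^2-2M .
\]
By Cauchy--Schwarz and \eqref{flux}, the first term on the right is at least $M^2/2\pi$.
\end{proof}

\begin{lemma}\label{grad}
Let $-\Delta v=\mu\ge0$ in $B_1$, and let $0<r\le\frac12$. Suppose that $\|v\|_{L^1(B_1)}\le K$, and that $\mu(B_s)\le Ks^m$ for $r\le s\le1$. Then $\int_{B_r}|\nabla v|\le C(n)Kr^{n-1}$.
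\end{lemma}

\begin{proof}
Write $v$ as the Newtonian potential of $\mu\res B_1$ plus a harmonic function. The latter has $L^1$ norm at most $CK$, so its gradient is at most $CK$ on $B_{1/2}$. For the potential, use
\[
\int_{B_r}|y-z|^{1-n}dy\le Cr\min\{1,(r/|z|)^{n-1}\}.
\]
Integrating $d\mu(z)$ over dyadic annuli gives the bound $CKr\sum_{j\ge0}(2^jr)^m2^{-j(n-1)}\le CKr^{n-1}$.
\end{proof}

The next lemma is a finite version of the Vitali covering theorem. A ball has \emph{generation} $j$ if its radius lies in $(2^{-j-1},2^{-j}]$.

\begin{lemma}\label{cover}
Let $g$ be a nonnegative measure on $\R^m$, let $\alpha>0$ and $s_*\in(0,1)$, and let $G\subseteq B_1^m$ be measurable. Call a ball $B$ \emph{heavy} if it is centered in $G$, has radius at most $s_*$, and satisfies $g(B)\ge\alpha|B|$. Suppose that each point of $G$ is the center of heavy balls of at least $J$ different generations. Then
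\[
g(B^m_{1+s_*})\ge\alpha\big(|G|-C(m)J^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
Go through the generations in increasing order. At each one, choose a maximal family of disjoint heavy balls which are also disjoint from those already chosen. Let $\mathcal B$ be the resulting family. Then $\sum_{\mathcal B}|B|\le|B_2^m|$ and $g(B^m_{1+s_*})\ge\alpha\sum_{\mathcal B}|B|$. It remains to estimate the measure of $G\setminus\bigcup\mathcal B$.

Let $\xi$ lie in this set. A heavy ball of generation $j$ centered at $\xi$ meets some $B\in\mathcal B$ of generation $i\le j$. Then $\xi\in(1+2^{1+i-j})B$. Fix an integer $p\ge1$. If $j-i\ge p$ for some such pair, then $\xi\in(1+2^{1-p})B\setminus B$. Otherwise, $\xi\in3B$ for at least $J/p$ distinct balls $B\in\mathcal B$. Hence
\[
\Big|G\setminus\bigcup\mathcal B\Big|\le C(m)\big(2^{-p}+p/J\big),
\]
and we take $p=\lceil J^{1/2}\rceil$.
\end{proof}

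Finally, we state the two results from geometric measure theory used above.

\begin{theorem}[{Ambrosio--Soner \cite[Theorem 3.8]{AS}}]\label{AS}
Let $\nu$ be a Radon measure on $\Omega$. Let $A$ be a Borel field of symmetric matrices with $-I\le A\le I$ and $\tr A\ge m$, such that $\int A:DX\,d\nu=0$ for all $X\in C^1_c(\Omega;\R^n)$. If $\nu$ has positive upper $m$-density $\nu$-almost everywhere, then $\nu$ is the weight of a stationary rectifiable $m$-varifold.
\end{theorem}

\begin{theorem}[{Allard \cite[Theorem 1.(4)]{Al}}]\label{allard}
Let $F_j\ge0$ be bounded in $L^1(B_3^m)$. Suppose that $|\int F_j\,\partial_i\phi|\le\eps_j\|\phi\|_{C^1}$ for all $\phi\in C_c^1(B^m_3)$ and all $i$, where $\eps_j\to0$. Then $F_j-c_j\to0$ in $L^1(B_2^m)$ for suitable constants $c_j$.
\end{theorem}

\end{document}
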